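# Almost all prime knots are transversely non simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a two-string tangle such that every knot containing it is transversely non simple. By proving a pattern theorem for prime knots, we deduce that the proportion of transversely simple knots among the prime knots with at most $n$ crossings tends to zero.

## 1. Introduction

Besides its knot type, a transverse knot in the standard contact three-sphere has one classical invariant, the self-linking number $\mathrm{sl}$. A knot type is *transversely simple* if $\mathrm{sl}$ classifies its transverse representatives. This holds for the unknot [El], the torus knots and the figure-eight knot [EH1]. The first non simple knots were found by Birman and Menasco [BM] among closed 3-braids, and by Etnyre and Honda [EH3] among cables. Ng, Ozsváth and Thurston [NOT] detected more with the transverse invariant in knot Floer homology.

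Vértesi [Ve] proved a connected sum formula for this invariant and deduced that the sums $\#^n10_{132}$ are all non simple. Her formula was extended in [LOSS] and reproved combinatorially in [Ku]. Further non simple families were found later, among them twist knots [OS, ENV], other two-bridge knots [Fö] and cables [ELT]; see also [Ba, Wa]. In the opposite direction, Etnyre [Et] showed that a knot type has only finitely many transverse representatives with a given self-linking number. The known examples come from special constructions, and to our knowledge it was not known how common non simplicity is.

A connected summand is a one-string tangle, and cannot be used to produce prime knots. We work with two-string tangles instead. Knots are oriented. A knot *contains* an oriented tangle if some ball meets the knot in a copy of it. A transverse knot is *maximal* if its self-linking number is the largest possible in its knot type.

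**Theorem 1.1.** *There is an alternating two-string tangle $P$ with 30 crossings such that every knot containing $P$ is transversely non simple. A prime knot containing $k$ disjoint copies of $P$ has at least $k+1$ pairwise non isotopic maximal transverse representatives.*

The same argument gives exponential growth for hyperbolic knots.

**Theorem 1.2.** *There is a $c>0$ such that for every odd $k\ge3$ some hyperbolic alternating knot with $10k$ crossings has at least $c\,2^k/k$ pairwise non isotopic maximal transverse representatives.*

Next we show that a typical prime knot contains any given tangle.

**Theorem 1.3.** *Let $X$ be an oriented two-string tangle without local knots. Among the prime knots with at most $n$ crossings, the proportion of those containing at least $\log n$ disjoint copies of $X$ tends to $1$.*

As an application we strengthen "infinitely many" in [Ve] to "almost all".

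**Theorem 1.4.** *Among the prime knots with at most $n$ crossings, the proportion of transversely simple knots tends to $0$. In fact, the proportion of those with more than $\log n$ pairwise non isotopic maximal transverse representatives tends to $1$.*

Theorem 1.3 also proves a conjecture of Belousov and Malyutin [BeM].

**Corollary 1.5.** *For every nontrivial knot $J$, the proportion of satellites of $J$ among the prime knots with at most $n$ crossings tends to $1$.*

We do not determine the proportion of simple knots among hyperbolic knots, or among knots with exactly $n$ crossings.

The proof of Theorem 1.1 follows the treatment of connected sums by Etnyre and Honda [EH2], including Colin's isotopy discretization [Co]. The new point is that the HOMFLY polynomial can prevent the dividing curve of a Conway sphere from changing. Our invariant rests on an observation of Birman and Menasco [BM], that a negative flype can move self-linking number from one strand to another.

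Pattern theorems go back to Kesten [Ke], and Chapman [Ch] proved one for alternating knots. Inserting tangles into minimal diagrams of arbitrary prime knots is an idea of Malyutin [Ma, BeM], who with Belousov showed that the proportion in Corollary 1.5 does not tend to $0$. We also borrow their use of Wirtinger generators.

Section 2 collects the facts we need about tangles. In Section 3 we prove Theorems 1.1 and 1.2. Section 4 contains the proof of Theorem 1.3, and Section 5 the applications.

## 2. Preliminaries

### 2.1. Tangles

Let $B_0=D^2\times[-1,1]$. Its boundary $\Sigma$ has two punctures on the top and two on the bottom, separated by the *equator* $\partial D^2\times\{0\}$. A *tangle* is a pair of disjoint arcs in $B_0$, oriented from the bottom punctures to the top ones. Every oriented two-string tangle has this form for a suitable parametrization of its boundary.

We write $XY$ for the stacked product, $1$ for the trivial tangle and $\sigma$ for the positive crossing. A tangle is *pure* if each arc ends above its starting point. Closure means braid closure.

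We also use Conway's notation. Here $[m]$ is the horizontal twist with $[1]=\sigma$, and $+$ and $*$ are the horizontal and vertical sums. The disc separating the arcs of the rational tangle with fraction $\rho$ has boundary slope $\rho$. The equator has slope $0$. Because of the orientations, none of our tangles is rational with fraction $0$.

Put $X$ on the first two strands of the 3-braid $\sigma_2^bX\sigma_2^d$, and close up the third strand. The part outside $X$ consists of two twist regions, and the result is
$$\Phi_{b,d}(X)=X+([-b]*[-d]).$$
We need two cases:
$$\tau(X)=\Phi_{-1,2}(X)=X+[2],\qquad \omega(X)=\Phi_{-2,-3}(X)=X+M,$$
where $M=[2]*[3]$. Define
$$R=\sigma\,\tau(\sigma)=[1]*[3],\qquad Q=\omega(R),\qquad P=(Q\sigma)^3 .$$
These are alternating tangles with $4$, $9$ and $30$ crossings. The tangle $R$ is pure and rational, with fraction $3/4$. The tangle $Q$ is pure. Its left arc is the left arc of $R$ and is unknotted, while its right arc, taken alone, is tied in the $(2,-5)$ torus knot. Hence each arc of $P$, taken alone, is knotted.

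Let $G$ be the group of mapping classes of $\Sigma$ that preserve both the top pair and the bottom pair of punctures. It acts on tangles and on slopes. The stabilizer $G_0$ of the equator is generated by the two half twists, which act by $X\mapsto\sigma X$ and $X\mapsto X\sigma$. On slopes both act by $s(\rho)=\rho/(\rho+1)$. The operation $\tau$ is the action of an element $t\in G$ with $t(\rho)=\rho+2$. The image of $G$ in $PSL_2(\mathbb Z)$ is generated by $s$ and $t$, so $G$ is generated by $G_0$ and $t$. Note that $ts^{-1}t$ fixes the slope $0$.

### 2.2. Transverse tangles

Near the standard transverse unknot the contact structure is $\xi=\ker(d\theta+x\,dy-y\,dx)$. A closed $n$-braid of writhe $w$ that is $C^1$-close to this unknot is transverse, with $\mathrm{sl}=w-n$. By Bennequin [Be], every transverse link is transversely isotopic to such a braid. Moreover $\mathrm{sl}$ is bounded above in each knot type, by $-1$ for the unknot. The self-linking number of a knot is odd, and for a two-component link $\mathrm{sl}=\mathrm{sl}_1+\mathrm{sl}_2+2\,\mathrm{lk}$.

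A *Conway sphere* is a sphere meeting the link transversely in four points. Isotopies of spheres and balls are always ambient and preserve the link. A ball bounded by a Conway sphere is *convex* if it has an outward contact vector field along its boundary for which the points where the link exits lie in the positive region, and those where it enters lie in the negative region. By Giroux's criterion the dividing set is a single curve.

The basic example is a *box* $\{|\theta-\theta_0|\le\varepsilon,\ x^2+y^2\le r^2\}$, with rounded corners, around the first two strands of a closed braid. The contact vector field $2(\theta-\theta_0)\partial_\theta+x\partial_x+y\partial_y$ shows that the box and its complement are convex, with the equator as dividing curve.

We identify $B_0$ with a box in the trivial closed 2-braid. We choose the two strands tangent to this vector field near $\Sigma$, and so that they are exchanged by the contactomorphism $\iota(\theta,x,y)=(\theta,-x,-y)$. A ball is *standard* if its boundary is parametrized by $\Sigma$, and the parametrization extends to a contactomorphism of neighbourhoods preserving the strands and the sides.

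**Lemma 2.1.** *A ball bounded by a Conway sphere $S$ can be made convex by an isotopy supported near $S$. If it is convex, then a further such isotopy makes it standard, with any prescribed parametrization that takes the top punctures to the exit points and the equator to the dividing curve.*

*Proof.* By Gray's theorem and contact isotopy extension, it suffices to deform $\xi$ near $S$ through contact structures transverse to the link. First make $S$ a meridian disc of a standard neighbourhood of the link near each puncture. The punctures are then singularities of the characteristic foliation, with the correct signs. A generic perturbation away from them makes $S$ convex [Gi].

For the second claim, straighten the strands so that they are vertical in an invariant neighbourhood $S\times\mathbb R$. The given and the model invariant contact forms have the same dividing curve, so they are joined by a path $\alpha_\mu$ of such forms [Gi]. The vertical strands are transverse to every $\alpha_\mu$, since the punctures stay off the dividing curve. If $\mu$ varies slowly with the $\mathbb R$-coordinate, the resulting form is still contact. So we may stretch the neighbourhood and deform its middle part into the model. ∎

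A *transverse tangle* is a standard ball together with its transverse arcs. By the uniqueness of the tight ball [El], replacing it by another transverse tangle produces a transverse link in the standard $S^3$. The *closure* of a transverse tangle is obtained by putting it in place of $B_0$.

An *operator* is a transverse tangle from which a smaller standard ball has been removed. It acts on transverse tangles by filling the hole. It is a *layer of type* $g\in G$ if it is smoothly a product with four vertical strands and acts on smooth tangles as $g$.

### 2.3. The HOMFLY polynomial

Let $H_L(v,z)$ be the HOMFLY polynomial, with $v^{-1}H_+-vH_-=zH_0$ and value $1$ on the unknot. Let $\mathcal O\subset\mathbb Q(v,z)$ be the ring of functions without a pole along $v=0$. The Morton–Franks–Williams inequality [Mo, FW] says that for every transverse link $T$,
$$\langle T\rangle:=v^{-\mathrm{sl}(T)-1}H_T\in\mathcal O .$$
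This is an invariant of $T$ as a framed link, where the framing comes from a nonvanishing section of $\xi$. It satisfies the framed skein relation $\langle L_+\rangle-\langle L_-\rangle=z\langle L_0\rangle$.

Let $V$ be the corresponding skein module of framed tangles over $\mathbb Q(v,z)$. It is the commutative algebra with basis $1,\sigma$ and relation $\sigma^2=z\sigma+1$. Thus
$$\sigma^j=F_{j-1}+F_j\sigma,\qquad F_0=0,\quad F_1=1,\quad F_{j+1}=zF_j+F_{j-1}.$$
For $j\neq0$, the polynomial $F_j$ has degree $|j|-1$.

Fix a section of $\xi$ on $B_0$ that gives braids their blackboard framing. Its restriction to $\Sigma$ extends over every transverse tangle, operator and link exterior, since these have $H_1=0$. So a transverse tangle $X$ has a class $[X]\in V$, an operator $Z$ has a class $[Z]\in\mathrm{End}(V)$, and the rest of a link defines a linear form on $V$. These are compatible with gluing. Since framings add, we have the following two facts.

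**(F1)** If $X'$ is smoothly isotopic to $X$ relative to the boundary, then $[X']=v^a[X]$ for some $a\in\mathbb Z$, and replacing $X$ by $X'$ in any link lowers $\mathrm{sl}$ by $a$. Likewise, the classes of smoothly equivalent operators differ by a power of $v$.

**(F2)** Suppose a pure tangle is placed in an exterior that joins each top puncture to the puncture below it. Then the self-linking number of each component is the sum of a term depending only on the tangle and a term depending only on the exterior.

Closure defines a linear form $\mathrm{tr}$, with $\mathrm{tr}\,1=\delta=(1-v^2)/z$ and $\mathrm{tr}\,\sigma=1$. The pairing $\mathrm{tr}(XY)$ has determinant $\delta(z+\delta)-1$, which is a unit of $\mathcal O$. For a transverse tangle $X$, both $\mathrm{tr}[X]$ and $\mathrm{tr}(\sigma[X])$ are values of $\langle\cdot\rangle$. Hence
$$[X]\in\Lambda:=\mathcal O+\mathcal O\sigma .$$
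As $1$ and $\sigma$ are classes of transverse tangles, operators preserve $\Lambda$, and exteriors map $\Lambda$ to $\mathcal O$.

We write $\equiv$ for congruence modulo $v$. A transverse tangle or operator is *sharp* if its class is not $\equiv0$. Let $f$ be the reduction of $z\,\mathrm{tr}$ modulo $v$. Then $f(\sigma^j)=F_{j+1}$, which vanishes only for $j=-1$.

**Lemma 2.2.** *The following operations are realized by operators with the stated classes.*

1. *The operation $X\mapsto XY$, for a transverse tangle $Y$, with class multiplication by $[Y]$.*
2. *An element of $G_0$ acting on slopes as $s^j$, with class multiplication by $\sigma^j$.*
3. *The operations $\tau$ and $\omega$, with classes satisfying*
$$[\tau]X\equiv f(X)\cdot1,\qquad[\omega]X\equiv-X-(1+z^2)f(X)\cdot 1 .$$

*Proof.* We begin with (3). Up to a common power of $v$, closing the third strand sends $X$, $X\sigma_2$ and $\sigma_2X\sigma_2$ to $\delta X$, $X$ and $zX+\mathrm{tr}X$ respectively. Expanding $\sigma_2^b$ and $\sigma_2^d$, we find that $\Phi_{b,d}$ acts on $V$, up to a power of $v$, by
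$$X\mapsto\frac{F_{b+1}F_{d+1}-v^2F_{b-1}F_{d-1}}{z}\,X+F_bF_d\,\mathrm{tr}X .\tag{2.1}$$
For $(b,d)=(-1,2)$ and $(-2,-3)$ this has the stated reductions.

Take the closed 3-braid $\sigma_2^b\sigma_2^d$ with a box after each of the two factors. The complement of the two boxes, made standard by Lemma 2.1, is an operator realizing $\Phi_{b,d}$. Its class is $v^a$ times (2.1). It preserves $\Lambda$, so $a\ge0$. Putting the boxes back gives the original braid, whose invariant $\delta\,\mathrm{tr}\,\sigma^{b+d}$ is a unit. So $a=0$.

The same argument applies to the trivial closed 2-braid, whose invariant $\delta$ is a unit. For (1) use three boxes. For (2) use two nested boxes, the outer one reparametrized by the given element. ∎

From now on $R$ and $Q$ also denote the transverse tangles built with these operators.

### 2.4. Prime tangles and characteristic spheres

A tangle without local knots is either rational or *prime*. It is prime if and only if its double branched cover is irreducible with incompressible boundary [Li].

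A prime knot $K$ defines an irreducible orbifold with cone angle $\pi$ along $K$. Its toric suborbifolds are the Conway spheres and the tori disjoint from $K$. We use the theorem of Bonahon and Siebenmann [BS]: a compact irreducible orientable 3-orbifold without bad suborbifolds can be cut along finitely many disjoint incompressible toric suborbifolds into pieces that are Seifert fibred or atoroidal, and a minimal such family is unique up to isotopy. We call it a *characteristic family*.

## 3. Proof of Theorems 1.1 and 1.2

### 3.1. Conway spheres with a fixed dividing curve

**Lemma 3.1.** *For each $g\in G$ there is a layer $L_g$ of type $g$ with the following property. If $g\in G_0$, then $[L_g]$ is multiplication by a power of $\sigma$. Otherwise*
$$[L_g]X\equiv\kappa\,f(\sigma^jX)\,\sigma^i$$
*for some integers $i,j$ and some nonzero $\kappa\in\mathbb Q(z)$.*

*Proof.* Since $ts^{-1}t$ fixes the equator, $t^{-1}\in G_0tG_0$. So we can write $g=g_0tg_1\cdots tg_m$ with $g_i\in G_0$. Choose $m$ minimal, and let $g_i$ act on slopes as $s^{j_i}$. For $0<i<m$ we have $j_i\ne-1$, as otherwise $tg_it\in G_0$ and the word could be shortened.

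Compose the corresponding layers of Lemma 2.2. For $m\ge1$ the reduction of the composite has the stated form, with $\kappa=\prod_{0<i<m}f(\sigma^{j_i})\ne0$. ∎

Call a transverse tangle $X$ *rigid* if $f(\sigma^j[X])\neq0$ for all $j\in\mathbb Z$. Equivalently, the reduction of $[X]$ is not a multiple of a power of $\sigma$. By Lemma 2.2,
$$[R]\equiv z\sigma,\qquad[Q]\equiv-z(\sigma+z+z^3).$$
When both coefficients of $\sigma^j$ are nonzero, their degrees differ by one. Hence $Q$ is rigid, and so is $\sigma Q$.

**Proposition 3.2.** *Let $X$ and $Y$ be rigid, and let $T$ be a maximal transverse knot. Suppose that a ball $C$ meets $T$ in a tangle smoothly equivalent to $XY$, and let $B\subset C$ be the ball containing $X$. Whenever $B$ is isotoped to be convex, its dividing curve is isotopic to the equator of $X$. Moreover, the tangle in $B$ is sharp for every standard parametrization.*

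*Proof.* Carry $C$ along with the isotopy. Make $B$ and $C$ standard by Lemma 2.1, and let their parametrizations differ from the original ones by $g,h\in G$. Let $X_1$ be the transverse tangle in $B$, and let $Z_1$ be the operator $C\setminus\mathrm{int}\,B$. They are smoothly equivalent to
$$X_0=L_gX\qquad\text{and}\qquad Z_0=L_h\circ(\,\cdot\,Y)\circ L_{g^{-1}} .$$

By Lemma 3.1 and the rigidity of $X$, the tangle $X_0$ is sharp. The image of the reduction of $[L_{g^{-1}}]$ contains a power of $\sigma$. Since $Y$ is rigid, the product of this power with $[Y]$ is not killed by the reduction of $[L_h]$. So $Z_0$ is sharp too. By (F1),
$$[X_1]=v^a[X_0],\qquad[Z_1]=v^b[Z_0],\qquad a,b\ge0 .$$

The operator $L_{g^{-1}}L_g$ is smoothly trivial, so its class is $v^d\cdot\mathrm{id}$ with $d\ge0$. If $g\notin G_0$, the reduction of $[L_g]$ is singular, and then $d>0$.

The tangle in $C$ therefore has class $v^{a+b+d}[L_h(XY)]$. Replacing it by $L_h(XY)$ preserves the knot type and raises $\mathrm{sl}$ by $a+b+d$. As $T$ is maximal, $a=b=d=0$. Thus $g\in G_0$ and $X_1$ is sharp. ∎

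### 3.2. An invariant of maximal transverse knots

Call a ball $B$ *shielded* if it is as in Proposition 3.2, with $X=Q$ and $Y=\sigma Q$. For instance, the first $Q$-ball in a copy of $P$ is shielded.

Let $T$ be maximal and $B$ shielded. Isotope $B$ to a standard ball whose tangle is pure. By Proposition 3.2, this tangle differs smoothly from $Q$ by an element of $G_0$. Its closure therefore consists of an unknot and a $(2,-5)$ torus knot. Let $\nu(T,B)$ be the self-linking number of the unknot.

**Lemma 3.3.** *The integer $\nu(T,B)$ depends only on $T$ and the isotopy class of $B$.*

*Proof.* Consider an isotopy between two such positions of $B$. Over a short time interval the moving ball stays inside a fixed, slightly larger ball, with a product region in between. So the two positions are joined by a finite chain of balls in which consecutive ones are nested and cobound a product. By Lemma 2.1 we may assume that all of them are standard, with pure tangles.

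It remains to compare two tangles $X_1$ and $LX_1$, where $L$ is a layer. By Proposition 3.2 the type of $L$ lies in $G_0$, so $[L]=v^a\sigma^j$ for some $a,j$. Both tangles are sharp, so $a=0$. Both are pure, so $j$ is even.

The closure of $L(1)$ has the same link type and the same invariant $\langle\cdot\rangle$ as the closed braid $\sigma^j$. Hence it has $\mathrm{sl}=j-2$ and $\mathrm{lk}=j/2$. Its two components are unknots whose self-linking numbers add up to $-2$, so each has self-linking number $-1$. The same is true for the closure of $1$. By (F2), the closures of $X_1$ and $LX_1$ have the same self-linking number on corresponding components. ∎

**Lemma 3.4.** *There is a transverse tangle $Q'$, smoothly isotopic to $Q$ and with $[Q']=[Q]$, such that the unknotted components of the closures of $Q$ and $Q'$ have different self-linking numbers.*

*Proof.* The closure of $R$ has the same link type and the same invariant $\langle\cdot\rangle$ as the closed braid $\sigma_1\sigma_2^{-1}\sigma_1\sigma_2^2$. So it has $\mathrm{sl}=0$ and $\mathrm{lk}=2$. The self-linking numbers of its components are odd and add up to $-4$, hence they are different.

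Let $R'$ be $R$ with its boundary reparametrized by $\iota$. Rational tangles are invariant under this rotation, so $R'$ is smoothly isotopic to $R$. The closure of $R'$ is the image under $\iota$ of the closure of $R$, so the self-linking numbers of the left and right components are exchanged. Thus $[R']=[R]$, while the left arcs of $R$ and $R'$ have different framings. By (F2), $Q'=\omega(R')$ has the required properties. ∎

Denote these two self-linking numbers by $\nu_0$ and $\nu_1$.

**Proposition 3.5.** *Let $B_1,\dots,B_k$ be disjoint shielded balls for a knot $K$. For every $\epsilon\in\{0,1\}^k$ there is a maximal representative $T_\epsilon$ of $K$ with $\nu(T_\epsilon,B_i)=\nu_{\epsilon_i}$ for all $i$.*

*Proof.* Take any maximal representative. By Proposition 3.2 and Lemma 2.1, the balls can be made standard with their given parametrizations. The tangle in each is then sharp and smoothly isotopic to $Q$. By (F1), replacing it by $Q$ or $Q'$ does not change $\mathrm{sl}$. ∎

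### 3.3. The balls are characteristic

A transverse isotopy may permute the shielded balls. The next lemma controls this. It is stated in the generality needed in Section 4.

**Lemma 3.6.** *Let $A=\omega(Y)$, where $Y$ is either $R$ or a prime tangle, and let $K$ be a knot containing $(A\sigma)^3$.*

1. *The tangle $(A\sigma)^3$ is prime, and some prime summand of $K$ contains it. In particular $K$ is nontrivial.*
2. *If $K$ is prime and disjoint copies of $(A\sigma)^3$ are given, then some characteristic family contains the boundaries of all their $A$-balls. The pieces inside and outside each of these spheres are Seifert fibred, with fibre slopes $\infty$ and $0$.*
3. *Any two balls that are bounded by members of this family and meet $K$ in copies of $A$ are equal or disjoint.*

*Proof.* Let $C$ be the ball of a copy. Cut it along the three $A$-spheres, along the spheres around the tangles $M$, and, if $Y$ is prime, along the spheres around the tangles $Y$. Apart from the copies of $Y$, the pieces have the following double branched covers.

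- The central piece of $C$ gives the product of a four-holed sphere with $S^1$, with fibre slope $0$.
- The outer piece of $A$ gives a Seifert manifold with fibre slope $\infty$. Its base is a pair of pants if $Y$ is prime, and an annulus with a cone point of order $4$ if $Y=R$.
- The tangle $M$ gives a Seifert manifold over a disc with cone points of orders $2$ and $3$.

All the covers are irreducible with incompressible boundary, so $(A\sigma)^3$ is prime.

Untie the local knots outside $C$. This writes $K=K_0\#J$, where $K_0$ meets the complement of $C$ in a prime or a rational tangle. In the rational case its slope is not $0$, because of the orientations, so the fibration of the central piece extends over it. In both cases the double branched cover of $K_0$ is irreducible and contains an incompressible torus. Hence $K_0$ is nontrivial and prime, which proves (1).

If $K$ is prime, then $J$ is trivial. So the boundary of each given copy is incompressible, unless there is only one copy and its complement is rational. In that case we merge the complement with the central piece. Add characteristic families of the remaining pieces to our spheres, and delete members until the family is minimal. The two pieces adjacent to an $A$-sphere have unique fibrations, with different slopes along it. A piece containing both would be neither atoroidal nor Seifert fibred. So no $A$-sphere is deleted, which proves (2).

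Inside a ball bounded by a member, the family restricts to a characteristic family of that ball. All balls as in (3) therefore contain the same number of pieces, and none properly contains another. In particular none contains the complement of a given $A$-ball of a copy, because that complement contains the other two. So each is equal to or disjoint from this $A$-ball. It follows that no two of them cover $S^3$, which proves (3). ∎

*Proof of Theorem 1.1.* Let $K$ be prime and contain $k$ disjoint copies of $P$. Fix a characteristic family. Let $\mathcal B$ be the set of balls bounded by its members that are isotopic to the first $Q$-ball of some copy of $P$. By Lemma 3.6 these balls are pairwise disjoint, and $|\mathcal B|\ge k$.

Every diffeomorphism of $(S^3,K)$ preserving both orientations permutes $\mathcal B$ up to isotopy. By Lemma 3.3, the number of $B\in\mathcal B$ with $\nu(T,B)=\nu_1$ is therefore a transverse isotopy invariant of the maximal representative $T$. By Proposition 3.5 it takes every value from $0$ to $|\mathcal B|$.

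Now let $K$ be any knot containing $P$. By Lemma 3.6(1), it has a prime summand with two different maximal representatives. By [EH2, Theorem 3.4], the Legendrian representatives of $K$ correspond to tuples of Legendrian representatives of its prime summands, up to permuting equal summands and moving a stabilization from one summand to another. Transverse isotopy corresponds to Legendrian isotopy after negative stabilizations [EH1].

It follows that the maximal representatives of $K$ are the sums of maximal representatives of the summands. No positive stabilization can occur in a Legendrian approximation of such a summand, so the unordered tuple of transverse summands is an invariant. Hence $K$ has two different maximal representatives. ∎

*Proof of Theorem 1.2.* Let $K$ be the closure of $(Q\sigma)^k$. It has a reduced prime alternating diagram with $10k$ crossings. It is not a $(2,m)$ torus knot, since its double branched cover is toroidal. So it is hyperbolic [Me].

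Its volume is $O(k)$, and the volumes of hyperbolic 3-orbifolds are bounded away from zero. By Mostow rigidity and Waldhausen's theorem, $(S^3,K)$ thus has $O(k)$ isotopy classes of diffeomorphisms.

All $k$ of its $Q$-balls are shielded, so Proposition 3.5 gives $2^k$ representatives $T_\epsilon$. If $T_\epsilon$ and $T_{\epsilon'}$ are transversely isotopic, then by Lemma 3.3 the vector $\epsilon'$ is determined by $\epsilon$ and the isotopy class of the induced diffeomorphism. So each transverse class contains $O(k)$ of the $T_\epsilon$. ∎

## 4. Proof of Theorem 1.3

Let $N(n)$ be the number of prime knots with at most $n$ crossings. It grows at least exponentially [ES]. We will show that almost every prime knot has many inequivalent places at which a copy of $X$ can be inserted. If many knots had few copies of $X$, these insertions would produce too many new prime knots.

Put $Y=PX$ and $A=\omega(Y)$. The double branched cover of $Y$ is glued from those of $P$ and $X$ along an annulus of slope $0$, which is incompressible in both. So $Y$ is prime and Lemma 3.6 applies. All constants may depend on $X$.

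### 4.1. Encoding graphs by knots

Consider a diagram on $S^2$ of oriented closed curves in which some double points are declared to be *vertices*, the others being crossings. We assume that every curve passes through a vertex, and we allow the vertices to carry labels from a fixed finite set.

Such a diagram represents a spatial graph $\Gamma$. Each vertex has a ball neighbourhood identified with $B_0$, with the two incoming edges at the bottom. Two graphs are *equivalent* if an orientation preserving diffeomorphism of $S^3$ matches them, together with these identifications and labels.

A *ring* is an embedded curve $\gamma$ of the diagram that passes through no crossing, and whose edges can be deleted without disconnecting $\Gamma$. It is the oriented boundary of a disc in $S^2$. Thickening this disc gives a ball $B_\gamma$. The sphere $\partial B_\gamma$ meets $\Gamma$ exactly in $\gamma$, which divides it into an upper and a lower hemisphere.

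**Lemma 4.1.**

1. *An equivalence taking a ring $\gamma$ to a ring $\gamma'$ can be isotoped to take $B_\gamma$ to $B_{\gamma'}$ and upper hemisphere to upper hemisphere.*
2. *A sphere meeting $\Gamma$ in two points, neither on $\gamma$, can be isotoped off $\partial B_\gamma$.*

*Proof.* The exterior of the connected graph $\Gamma$ is irreducible. In (1), the two upper hemispheres agree in the vertex balls, and along each edge $e$ of $\gamma'$ they differ by some number $n_e$ of full twists. Both are discs in the exterior, so $\sum n_e\mu_e=0$ in its first homology, where $\mu_e$ is the meridian of $e$. Each $e$ lies on a cycle containing no other edge of $\gamma'$, so all $n_e$ vanish. The two discs then have the same boundary, and are isotopic by irreducibility. The lower hemispheres are treated in the same way.

In (2), an intersection circle that is innermost on a hemisphere bounds a disc missing $\Gamma$. So it does not separate the two points on the sphere, and irreducibility lets us remove it. ∎

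Call $\Gamma$ *prime* if the following hold:

- it is connected and has no loops or cut vertices;
- every sphere meeting it in two interior points of edges bounds a ball that meets it in an unknotted arc of an edge.

Fill each vertex of a prime graph with $(A\sigma)^3$ or $(A\sigma)^3\sigma$. If two different components meet at a vertex, switching the choice there merges them. So we can make the choices so that the result is a knot $K_\Gamma$.

**Lemma 4.2.** *There is an integer $c$ with the following properties.*

1. *If $\Gamma$ is prime, with $m$ crossings and $p$ vertices, then $K_\Gamma$ is prime and has at most $m+cp$ crossings.*
2. *Suppose a characteristic family of a prime knot $K'$ bounds $q$ balls meeting $K'$ in copies of $A$. Then at most $c^p\binom q{3p}$ inequivalent prime graphs with $p$ vertices have $K_\Gamma=K'$.*

*Proof.* The complement of the vertex balls is an irreducible orbifold. Its boundary is incompressible, since a compressing disc would exhibit a loop or a cut vertex. Gluing in prime tangles gives an irreducible orbifold, which proves (1).

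By Lemma 3.6(2), the $3p$ inserted $A$-balls are among the $q$ balls. The two adjacent fibre slopes determine their boundary parametrizations up to a bounded number of choices. To recover $\Gamma$, we keep the first $A$-ball of each vertex as the vertex ball, and refill the other two with braids cancelling the factors $\sigma$. This takes a bounded number of choices per ball, including the labels. ∎

In (2), if $K'=K_\Gamma$ has $m$ crossings, then $q=O(m)$. Indeed, the balls are disjoint by Lemma 3.6(3), the double branched cover has a triangulation with $O(m)$ tetrahedra, and Kneser–Haken finiteness applies.

### 4.2. Cutting a diagram into blocks

Let $D$ be a diagram of a prime knot $K$ with at most $n$ crossings, and let $r\ge1$. By the separator theorem of Lipton and Tarjan [LT], the crossings can be partitioned into connected *blocks* of at most $r$ crossings each, with only $O(n/\sqrt r)$ edges joining different blocks.

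The *region* of a block is a thin neighbourhood of the subdiagram it spans, with the complementary discs that miss $D$ filled in. The boundary components of these regions are called *circles*. The *length* of a circle is the number of its intersections with $D$. Each length is positive and at most $4r$, and the total length is $O(n/\sqrt r)$.

Let $\pi_K$ be the knot group. A block or a disc in $S^2$ is *cyclic* if the Wirtinger generators of all arcs meeting it are equal in $\pi_K$. Since $K$ is nontrivial, some block is not cyclic. An unknotted arc in a ball has infinite cyclic group, generated by a meridian. This gives:

**(F3)** If a thickened disc lies in a ball that meets $K$ in an unknotted arc, then the disc is cyclic.

We will count knots by describing their groups, using two facts. First, a prime knot is determined by its group up to mirror image and reversal [Wh, GL]. Second, a connected plane graph with $e$ edges and a bounded amount of data on each edge can be described with $O(e)$ bits [Tu].

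The diagram in a disc has its own Wirtinger group, with one distinguished generator for each boundary point. This is the group of the tangle in the thickened disc. The distinguished generators are represented by loops in the upper hemisphere.

From now on put $j=\lceil\log^5n\rceil$.

**Lemma 4.3.** *There is a constant $c_1$ such that $N(n+y)\le c_1^{\,y+j}N(n)$ for all large $n$ and all $0\le y\le n$.*

*Proof.* Let $K$ be prime with at most $m$ crossings, where $m$ is large. Cut a diagram into blocks with $r=\lceil\log^4m\rceil$. Call a block with $w$ crossings and total boundary length $b$ *fat* if $b\le w/\log m$. The blocks that are not fat contain $O(m/\log m)$ crossings altogether.

Suppose first that all fat blocks are cyclic. Contract each of them to a point, and identify the generators meeting there. We get a plane graph with $O(m/\log m)$ edges that determines $\pi_K$. So there are $e^{o(m)}\le N(m)/2$ such knots.

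Otherwise choose a fat block that is not cyclic. The complement of its region is a union of discs. Place the non-cyclic ones side by side to form a single tangle diagram $\Theta$, with $b'\le b$ ends. The group $\pi_K$ is determined by the group of $\Theta$ with its distinguished generators, together with $O(w)$ bits. These bits describe the block and say which discs are cyclic. If $\Theta$ is empty, they determine $\pi_K$ alone.

Assume $\Theta$ is not empty. It has no local knot. Indeed, since $K$ is prime, the complement of such a local knot would be a ball with an unknotted arc containing our block, contrary to (F3). In particular $b'\ge4$.

Draw two concentric rings around $\Theta$, meeting each end in a vertex. Outside them, join the ends in pairs by disjoint oriented arcs. The resulting graph $\Gamma$ contains the prism over a $b'$-gon as a spanning subgraph. So it has no cut vertex and no two-edge cut, and it clearly has no loop. A sphere meeting $\Gamma$ twice therefore cuts off an arc of a single edge. If this edge lies in $\Theta$, the arc is unknotted by Lemma 4.1(2). Otherwise the edge lies on a planar cycle, and the arc is again unknotted. Thus $\Gamma$ is prime.

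The prime knot $K_\Gamma$ has at most $m-w+2cb\le m-w/2$ crossings. By Lemmas 4.2 and 4.1(1), it determines $\Theta$ with the help of $O(b\log m)=O(w)$ further bits. Taking $u=\lceil w/2\rceil$, we obtain a constant $c_2\ge1$ with
$$N(m)\le2\sum_{u=1}^{r}c_2^{\,u}N(m-u).$$
Hence $N(m)\le(4c_2)^uN(m-u)$ for some $u$ with $1\le u\le r$. Start from $m=n+y$ and iterate until the argument is at most $n$. As $r\le j$ throughout, the lemma follows. ∎

Now take $r=\lceil(\log n)^{1/2}\rceil$. For each prime knot $K$ with at most $n$ crossings, fix a diagram with at most $n$ crossings, a partition into blocks, and a non-cyclic *root* block. On each circle fix a first intersection point with the diagram.

The *inside* of a circle $\gamma$ is the disc not containing the root block, and $B_\gamma$ is its thickening. We call $\gamma$ cyclic if its inside is. Two circles have the same *type* if a diffeomorphism of $(S^3,K)$, preserving both orientations, matches their balls, upper hemispheres and first points.

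Fix an integer $\lambda\ge 2$. Call $K$ *poor* if, for every $b$, its non-cyclic circles of length $b$ have fewer than $j\lambda^b$ types.

**Lemma 4.4.** *For fixed $\lambda$, the number of poor knots is $e^{o(n)}$.*

*Proof.* We describe the group of a poor knot with $o(n)$ bits. Label each circle either as cyclic, or by its length $b$ and the number of its type. A label takes $O(b+\log j)$ bits, so all labels together take $O(n\log j/\sqrt r)=o(n)$ bits.

The circles cut $S^2$ into regions of blocks and *gaps*, which contain no crossings. For each non-cyclic type, choose a representative with the fewest circles inside it. Record the part of the diagram between this representative and the next circles inside, together with the labels and first points of all circles bounding that part. Record the region of the root block in the same way.

Each recorded part, with its boundary circles, is a connected plane graph. The gaps cost $O(n/\sqrt r)$ bits in total. There are at most $4rj\lambda^{4r}=n^{o(1)}$ types, and each region of a block costs $O(r)$ bits. So the whole record has $o(n)$ bits.

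It remains to recover $\pi_K$. Let $\pi_\gamma$ be the Wirtinger group of the inside of $\gamma$. A *model* for $\gamma$ is a quotient of $\pi_\gamma$ through which the map $\pi_\gamma\to\pi_K$ factors, taken with its ordered distinguished generators and up to isomorphism. Models have three properties.

- If $\gamma$ is cyclic, then $\mathbb Z$ is a model for it.
- If $\gamma$ and $\gamma'$ have the same type, a model for one is a model for the other. Indeed, the diffeomorphism matches $\pi_\gamma$ with $\pi_{\gamma'}$, together with their distinguished generators and the kernels of their maps to $\pi_K$.
- Given models for the next circles inside $\gamma$, gluing them to the Wirtinger presentation of the part in between gives a model for $\gamma$.

By induction on the number of circles inside a representative, the record yields a model for every type. Gluing these to the root block gives a quotient of $\pi_K$ through which the identity of $\pi_K$ factors. This is $\pi_K$ itself. ∎

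*Proof of Theorem 1.3.* Put $k=\lceil\log n\rceil$. Let $\mathcal K_b$ be the set of prime knots with at most $n$ crossings such that

- the knot does not contain $k$ disjoint copies of $X$, and
- its non-cyclic circles of length $b$ have at least $j\lambda^b$ types.

Given $K\in\mathcal K_b$, choose $j$ of these types and one circle of each. There are at least $\binom{j\lambda^b}{j}\ge\lambda^{bj}$ choices of types. Add the chosen circles to the diagram as rings. This gives a graph $\Gamma$ with $p=bj$ vertices, whose labels record the ring strands and the first points. By Lemma 4.1(1), the graph determines $K$ and the set of chosen types.

**Claim 1.** *The graph $\Gamma$ is prime.*

The knot $K$ passes through every vertex, and each ring has at least two vertices. So $\Gamma$ has no loops or cut vertices. A sphere meeting $\Gamma$ twice does so either on one ring or on $K$.

In the first case, the side of the sphere not containing $K$ meets $\Gamma$ in an arc of one edge. This arc is unknotted because the ring is.

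In the second case, one side $U$ meets $K$ in an unknotted arc. If $U$ contained a vertex, it would contain a whole ring $\gamma$. By Lemma 4.1(2) we could then assume $\partial B_\gamma\subset U$. By (F3), the inside or the outside of $\gamma$ would be cyclic. But the inside is non-cyclic by choice, and the outside contains the root block. This proves the claim.

**Claim 2.** *A characteristic family of $K_\Gamma$ bounds fewer than $3p+k$ balls that meet $K_\Gamma$ in copies of $A$.*

By Lemma 3.6, we may assume that the $3p$ inserted $A$-balls are among them, and all the balls are pairwise disjoint. Refill the $3p$ balls with braids so that each vertex becomes a crossing. This turns $K_\Gamma$ into a link consisting of $K$ and the rings, each ring being an unknot.

Each remaining ball contains a copy of $Y=PX$. A ring cannot contain exactly one arc of this copy of $P$, since that arc is knotted. It cannot contain both arcs, by Lemma 3.6(1). So both arcs of $Y$ lie on $K$, and $K$ contains $X$ inside this ball. Hence fewer than $k$ balls remain, which proves the claim.

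By Lemma 4.2, the knot $K_\Gamma$ is prime with at most $n+cbj$ crossings, and it arises from at most $2^k(8c)^{bj}$ of our graphs. Since $b\le4r$, we have $cbj\le n$ for large $n$. Lemma 4.3 now gives
$$|\mathcal K_b|\,\lambda^{bj}\le2^k(8c)^{bj}N(n+cbj)\le2^k\bigl(8c\,c_1^{\,c+1}\bigr)^{bj}N(n).$$
The constants $c$ and $c_1$ do not depend on $\lambda$, so we may choose $\lambda\ge16c\,c_1^{\,c+1}$. Then $|\mathcal K_b|\le2^{k-bj}N(n)$.

A prime knot with at most $n$ crossings and without $k$ disjoint copies of $X$ is either poor or lies in some $\mathcal K_b$. By Lemma 4.4, the proportion of such knots is at most
$$2^{k+1-j}+e^{o(n)}/N(n),$$
which tends to $0$. ∎

## 5. Proof of Theorem 1.4 and Corollary 1.5

*Proof of Theorem 1.4.* The tangle $P$ is prime by Lemma 3.6(1), so it has no local knots. By Theorem 1.3, a proportion tending to $1$ of the prime knots with at most $n$ crossings contain at least $\log n$ disjoint copies of $P$. By Theorem 1.1, each of these has more than $\log n$ pairwise non isotopic maximal transverse representatives. ∎

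*Proof of Corollary 1.5.* Let $X$ consist of two parallel, equally oriented strands inside a tube tied in the knot $J$. This tangle has no local knots. If a knot contains $X$ in a ball, then the union of the tube and the complement of the ball is a solid torus of knot type $J$. The knot lies in this solid torus with winding number $2$, so it is a satellite of $J$. Now apply Theorem 1.3. ∎
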